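\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Rp}{\mathbb{R}_+^\ast}
\newcommand{\wt}{\widetilde}
\newcommand{\cInt}{\overline{\operatorname{Int}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nor}{Nor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Alt}{Alt}

\title[Group factors with a prescribed fundamental group]{Finitely generated groups whose von Neumann algebra has a prescribed fundamental group}
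\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $S$ be a countable subgroup of $\Rp$. We construct a finitely generated icc group $G$ such that the fundamental group of the II$_1$ factor $\cL(G)$ equals $S$. In particular the fundamental group of a group factor can differ from both $\{1\}$ and $\Rp$. The proof also yields a II$_1$ factor with trivial fundamental group all of whose amplifications are group factors.
\end{abstract}

Murray and von Neumann \cite{MvN} attached to a II$_1$ factor $M$ its fundamental group $\cF(M)=\{t>0 \mid M^t\simeq M\}$ and showed that it equals $\Rp$ when $M$ is hyperfinite. Connes \cite{Connes} proved that $\cF(\cL(G))$ is countable if $G$ is an icc group with property (T). The first factor with trivial fundamental group was found by Popa \cite{PopaBetti}, who then showed in \cite{PopaMalleable} that every countable subgroup of $\Rp$ is the fundamental group of a separable II$_1$ factor. Other constructions were given in \cite{IPP}, \cite{Houdayer}, and Popa and Vaes \cite{PVFundamental} realized many uncountable subgroups.

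In these constructions the prescribed group enters through a non-tracial state, a family of amplifications or an infinite measure space, so they do not come with a presentation as $\cL(G)$. It is natural to ask which subgroups occur for group factors. The computations we know of give either $\Rp$, as for McDuff group factors and $\cL(\mathbb{F}_\infty)$ \cite{Radulescu}, or $\{1\}$, as in \cite{PopaBetti}, \cite{PVActa}, \cite{CDHK}, \cite{CIOS} and, for property (T) lattices, \cite{Lattices}. The recent property (T) factors with non-trivial fundamental group of \cite{Twisted} are twisted group algebras. We are not aware of an earlier countable group, finitely generated or not, for which $\cF(\cL(G))$ was shown to be anything else.

\vspace{0.3cm}

The main result of this paper solves the realization problem for all countable subgroups.

\begin{theoremx}\label{Thm=A}
For every countable subgroup $S\subseteq\Rp$ there is a finitely generated icc group $G$ with $\cF(\cL(G))=S$.
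\end{theoremx}

Ioana, Peterson and Popa \cite{IPP} realize $S$ by a free product $\ast_{s\in S}P^s$, where $P$ is a rigid factor with $\cF(P)=\{1\}$. There are two obstacles to doing this with groups. The first is that all the $P^s$ should be group factors, which fails for the W$^\ast$-superrigid factors of \cite{CIOS}. We show that a Bernoulli crossed product has this property.

\begin{theoremx}\label{Thm=B}
Let $P=\cL(\ZZ\wr(\ZZ\ast\Alt(5)))$. For every real $r>0$ there is a countable perfect group $G_r$ with $\cL(G_r)\simeq P^{1/r}$.
\end{theoremx}

The orbit equivalences behind Theorem \ref{Thm=B} build on those of Bowen \cite{Bowen1}, \cite{Bowen2} (see also \cite{MRV}) and on the Ornstein--Weiss map \cite{OW}; here we need them for irrational $r$ as well. The second obstacle is that an infinite free product is not finitely generated, and that imposing relations usually destroys the trace scaling automorphisms. We use the embedding of B.~H.~Neumann and H.~Neumann \cite{NN} into a two-generator group. The classification of amenable group actions on McDuff factors \cite{Ocneanu}, \cite{Masuda} shows that trace scaling automorphisms extend along it. One further amalgamation then removes the unwanted ones.

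To bound the fundamental group from above we follow the strategy that Borst and Caspers \cite{BC} introduced for strong solidity of right-angled Coxeter groups. One applies the three alternatives of Vaes \cite{Vaes} to a whole family of free product decompositions, and if none of them locates the given subalgebra, then the resulting relative amenability statements combine to give amenability. The reader may wish to start with Section \ref{Sect=Main}, where this is carried out. Sections \ref{Sect=Amplification}, \ref{Sect=Amenability} and \ref{Sect=Scaling} are independent of each other and contain Theorem \ref{Thm=B}, the lemma on relative amenability and the extension of automorphisms.

\section{Preliminaries}

\subsection{Amplifications and automorphisms}
Groups are countable and von Neumann algebras have separable predual. The canonical unitaries of $\cL(G)$ are denoted by $u_g$. For a II$_1$ factor $M$ we put $\wt M=B(\ell^2)\otimes M$. Then $\cF(M)$ is the set of $t$ for which some automorphism of $\wt M$ scales the trace by $t$. Up to an inner automorphism, a trace preserving $\theta\in\Aut(\wt M)$ has the form $\id\otimes\theta_0$, and $\theta$ is approximately inner if and only if $\theta_0$ is. The approximately inner automorphisms form a normal subgroup $\cInt(\wt M)$. If $M$ is hyperfinite it contains all trace preserving automorphisms.

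\begin{theorem}[Dykema--R\u{a}dulescu \cite{DR}]\label{Thm=DR}
For a countably infinite family of II$_1$ factors $M_i$ and $t>0$ we have $(\ast_i M_i)^t\simeq\ast_i M_i^t$.
\end{theorem}

An action $\alpha$ of a group on a factor is \emph{centrally free} if each $\alpha_g$ with $g\neq e$ acts non-trivially on centralizing sequences.

\begin{theorem}[Masuda \cite{Masuda}, extending \cite{Ocneanu}]\label{Thm=Masuda}
Let $\alpha,\alpha'$ be centrally free actions of an amenable group $\Lambda$ on a McDuff factor $\mathcal N$, with $\alpha'_g\alpha_g^{-1}\in\cInt(\mathcal N)$ for all $g$. Then there are $\theta\in\cInt(\mathcal N)$ and a unitary $\alpha$-cocycle $(v_g)_g$ such that $\theta\alpha'_g\theta^{-1}=\Ad v_g\circ\alpha_g$ for all $g\in\Lambda$.
\end{theorem}

\subsection{Intertwining in amalgamated free products}
We write $A\prec_M N$ if a corner of $A$ embeds into $N$ inside $M$ in the sense of Popa \cite{PopaMalleable}. A II$_1$ factor with property (T) never intertwines into a subalgebra with the Haagerup property \cite{CJ}, \cite{PopaBetti}.

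\begin{theorem}[Theorems 1.1 and 5.1 of \cite{IPP}]\label{Thm=IPP}
Let $M=M_1\ast_{M_0}M_2$ be a tracial amalgamated free product.
\begin{enumerate}
\item Let $A\subseteq qM_1q$ with $A\not\prec_{M_1}M_0$ and let $x\in qM$. If $Ax\subseteq xM_1$ then $x\in M_1$. If $Ax\subseteq xM_2$ then $x=0$.
\item If $A\subseteq pMp$ has property (T), then $A\prec_M M_1$ or $A\prec_M M_2$.
\end{enumerate}
\end{theorem}

The following consequence is standard.

\begin{lemma}\label{Lem=Conjugate}
Let $M=M_1\ast_{M_0}M_2$ with $M_1$ a II$_1$ factor and $p\in M_1$ a projection. Let $A\subseteq pMp$ be a II$_1$ subfactor such that $N=A\vee(A'\cap pMp)$ is a factor. If $A\prec_M M_1$ and $A\not\prec_M M_0$, then $uNu^\ast\subseteq pM_1p$ for some unitary $u\in pMp$.
\end{lemma}
\begin{proof}
By \cite[Lemma 2.1]{BC} there are projections $p_0\in A$ and $q\in M_1$, a normal $\ast$-homomorphism $\psi:p_0Ap_0\to qM_1q$ and a non-zero partial isometry $v\in qMp_0$ with $\psi(x)v=vx$ and $\psi(p_0Ap_0)\not\prec_{M_1}M_0$. By Theorem \ref{Thm=IPP}(1) the relative commutant of $\psi(p_0Ap_0)$ lies in $M_1$. It contains $vv^\ast$ and $v(A'\cap pMp)v^\ast$. Moreover $v^\ast v=p_0p'$ for a projection $p'\in A'\cap pMp$. Hence $v^\ast v\in N$ and $vNv^\ast\subseteq M_1$.

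Cut $v$ by a projection of $N$ so that $\tau(v^\ast v)=\tau(p)/n$. Choose partial isometries $v_1,\dots,v_n\in N$ and $w_1,\dots,w_n\in M_1$ with $v_j^\ast v_j=v^\ast v$, $w_j^\ast w_j=vv^\ast$ and $\sum_j v_jv_j^\ast=\sum_j w_jw_j^\ast=p$. Then $u=\sum_j w_jvv_j^\ast$ is as required.
\end{proof}

\subsection{The factor $P$}\label{Sect=P}
We fix $B=\Alt(5)$ and $\Delta=\langle a\rangle\ast B$ with $a$ of infinite order. We put
\[
P=\cL(\ZZ\wr\Delta)\simeq L^\infty([0,1]^\Delta)\rtimes\Delta .
\]
This is a non-amenable II$_1$ factor. The group $\Delta$ is virtually free with first $\ell^2$-Betti number $59/60$, so $P$ has a unique Cartan subalgebra up to unitary conjugacy \cite{PVActa}. The associated equivalence relation has cost $1+59/60$, hence trivial fundamental group \cite{Gaboriau}. Therefore $\cF(P)=\{1\}$. By \cite{CSV} the factor $P$ has the Haagerup property, and so do its amplifications.

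\section{Amplifications of a Bernoulli crossed product}\label{Sect=Amplification}

The aim of this section is to prove Theorem \ref{Thm=B}. We first describe a class of $\Delta$-actions that are orbit equivalent to the Bernoulli shift. We then recognize an amplification of an algebraic action as a member of this class.

Let $\Delta_0=\{e\}$. For $k\geq1$ let $\Delta_k$ be the set of words $b_ka^{n_k}\cdots b_1a^{n_1}$ with all $b_j\in B\setminus\{e\}$ and with $n_j\neq0$ for $j\geq2$. Together these words represent each coset $\langle a\rangle g$ exactly once.

\begin{definition}\label{Dfn=Model}
Let $E$ be a countable $B$-set. A \emph{coloured transformation} $(W,\nu,T,c)$ is an ergodic measure preserving transformation $T$ of a non-atomic standard probability space $(W,\nu)$, together with a measurable map $c:W\to E$ whose law is $B$-invariant. A \emph{model} for it is a probability measure preserving action $\Delta\curvearrowright\Omega$ with a map $\pi:\Omega\to W$ of law $\nu$ such that:
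\begin{enumerate}
\item $\pi(a\omega)=T\pi(\omega)$, and $c(\pi(b\omega))=b\cdot c(\pi(\omega))$ for $b\in B$.
\item Call the variables $\pi(g\omega)$, $g\in\Delta_k$, \emph{generation $k$}. By (1) their colours are determined by generation $k-1$. Conditionally on all earlier generations they are independent, and each has law $\nu$ conditioned on its colour.
\item The generations together separate the points of a conull subset of $\Omega$.
\end{enumerate}
\end{definition}

These conditions determine the joint law of $(\pi(g\omega))_{g\in\Delta}$. So two models for isomorphic coloured transformations are conjugate. The change of generator in the next proof is Bowen's argument from \cite{Bowen1}.

\begin{lemma}\label{Lem=Model}
Every model is orbit equivalent to the Bernoulli shift $\Delta\curvearrowright[0,1]^\Delta$.
\end{lemma}
\begin{proof}
Let $(\Omega,\pi)$ be a model for $(W,\nu,T,c)$ and equip $E$ with the law of $c$. Let $T_0$ be the shift on $W_0=(E\times[0,1])^\ZZ$ and let $c_0$ be the $E$-coordinate at $0$. Put
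\[
\Omega_0=\{(\varepsilon_g,z_g)_{g\in\Delta}\in(E\times[0,1])^\Delta \mid \varepsilon_{bg}=b\cdot\varepsilon_g \text{ for } b\in B,\ g\in\Delta\}.
\]
Here the $z_g$ are independent and uniform, and one independent colour is chosen for each coset $Bg$. Let $\Delta$ act by right translation. With $\pi_0(\omega)=(\omega_{a^n})_{n\in\ZZ}$ this is a model for $(W_0,T_0,c_0)$. It is co-induced from $B\curvearrowright E\times[0,1]^B$. Any two essentially free measure preserving actions of $B$ on non-atomic standard probability spaces are conjugate. Hence $\Omega_0$ is conjugate to the action co-induced from $B\curvearrowright[0,1]^B$, which is the Bernoulli shift.

By Dye's theorem $T$ and $T_0$ are orbit equivalent. In an ergodic equivalence relation, two countable partitions with the same weights differ by an element of the full group. So there is a transformation $T'$ of $W$, with the same orbits as $T$, such that $(W,T',c)\simeq(W_0,T_0,c_0)$. Write $(T')^mw=T^{\kappa_w(m)}w$, where $\kappa_w$ is a permutation of $\ZZ$ fixing $0$. Put $a'\omega=a^{\kappa_{\pi(\omega)}(1)}\omega$. Then $a'$ is a measure preserving bijection with the same orbits as $a$, so $a'$ and $B$ define a new action of $\Delta$ with the same orbits as the old one.

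Generation $k$ for the new action is generation $k$ for the old one, re-indexed by a permutation of $\Delta_k$. This permutation is obtained by applying $\kappa_w$ to each exponent, where $w$ is the value of $\pi$ at the point reached so far. It is therefore a function of the generations before $k$. It follows that conditions (2) and (3) persist. Thus the new action is a model for $(W,T',c)$, and it is conjugate to $\Omega_0$.
\end{proof}

We now define the groups $G_r$. Let $L=\bigoplus_\NN B$, which has subgroups of order $60^k$ for all $k\geq0$. Using the expansion of $r$ in base $60$, choose a countable family $(F_i)_{i\in I}$ of finite subgroups of $L$, repetitions allowed, with
\[
\sum_{i\in I}\frac1{|F_i|}=r .
\]
Let $B_i=\{b_i\mid b\in B\}$ be copies of $B$. Let $H$ be the group obtained by amalgamating $L$ with each $F_i\times B_i$ along $F_i$. Let $\mathfrak a$ be the augmentation ideal of $\ZZ[L]$, and put
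\[
G_r=(\ZZ[H]\otimes_{\ZZ[L]}\mathfrak a)\rtimes H .
\]
The group $H$ is generated by perfect groups, and $\mathfrak a^2=\mathfrak a$ because $L$ is perfect. Hence $G_r$ is perfect.

\begin{theorem}\label{Thm=Amplification}
$\cL(G_r)$ is a II$_1$ factor and $\cL(G_r)^r\simeq P$.
\end{theorem}
\begin{proof}
Let $Y$ be the dual group of $\mathfrak a$ with its Haar measure. The action $L\curvearrowright Y$ is weakly mixing, since all non-zero elements of $\mathfrak a$ have infinite orbit. It is essentially free, since it is faithful and $Y$ is connected. We have $\cL(G_r)=L^\infty(X)\rtimes H$, where
\[
X=\{x:H\to Y\mid x(lh)=l\,x(h)\text{ for } l\in L\},\qquad (hx)(g)=x(gh).
\]
Values of $x$ on distinct cosets $Lh$ are independent, so this action is essentially free too.

Choose measurable maps $\rho_i:Y\to F_i$ with $\rho_i(fy)=f\rho_i(y)$ for $f\in F_i$. The set $Y_i=\rho_i^{-1}(e)$ has measure $1/|F_i|$, so
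\[
\Omega=\{(x,i)\in X\times I\mid x(e)\in Y_i\}
\]
has measure $r$. Let $\mathcal R$ be the equivalence relation on $\Omega$ given by $(x,i)\sim(x',i')$ if $x'\in Hx$. We normalize the measure and show that $\mathcal R$ is the orbit relation of a model. By Lemma \ref{Lem=Model}, $\mathcal R$ is then ergodic with von Neumann algebra $P$. Since $\Omega$ meets almost every $H$-orbit, $\cL(G_r)$ is then a factor and $\cL(G_r)^r\simeq P$.

\vspace{0.3cm}

\noindent{\it The coloured transformation.}
Let $E_i$ be the set of functions $B\to F_i$ modulo left multiplication by constants. It carries the uniform measure, and $B$ acts on it by right translation. Let $\varepsilon_i(x)\in E_i$ be the class of $b\mapsto\rho_i(x(b_i))$. As $B_i$ commutes with $F_i$, we have
\begin{equation}\label{Eqn=Colour}
\varepsilon_i(fx)=\varepsilon_i(x),\qquad \varepsilon_i(b_ix)=b\cdot\varepsilon_i(x),\qquad f\in F_i,\ b\in B.
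\end{equation}
Put $Y^+=Y\times\prod_{j\in I}E_j^{F_j\backslash L}$, with the product measure. The diagonal action of $L$ on $Y^+$ is essentially free. It is ergodic, being a product of weakly mixing actions. The map
\[
\pi^+:X\to Y^+,\qquad \pi^+(x)=\big(x(e),(\varepsilon_j(lx))_{j,F_jl}\big),
\]
is $L$-equivariant.

Let $W\subseteq Y^+\times I$ be the set of pairs $(\eta,i)$ for which the $Y$-coordinate of $\eta$ lies in $Y_i$, with its normalized measure. Let $\pi(x,i)=(\pi^+(x),i)$. Let $E=\bigsqcup_iE_i$, and let $c(\eta,i)\in E_i$ be the coordinate of $\eta$ at the trivial coset in $F_i\backslash L$. The relation on $W$ given by $(\eta,i)\sim(\eta',i')$ if $\eta'\in L\eta$ is measure preserving, ergodic and hyperfinite. So it is generated by a single transformation $T$.

\vspace{0.3cm}

\noindent{\it The action.}
For $(x,i)\in\Omega$ write $T(\pi^+(x),i)=(l\pi^+(x),i')$ with $l\in L$, and set $a(x,i)=(lx,i')$. For $b\in B$ set $b(x,i)=(fb_ix,i)$, where $f=\rho_i(x(b_i))^{-1}$. The latter is the action of $B_i$ on $X/F_i$. We obtain a measure preserving action of $\Delta$ on $\Omega$. Its orbit relation is $\mathcal R$, because $H$ is generated by $L$ and the $B_i$. Condition (1) of Definition \ref{Dfn=Model} follows from \eqref{Eqn=Colour}.

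\vspace{0.3cm}

\noindent{\it Conditions (2) and (3).}
Consider the Bass--Serre tree of $H$. It has \emph{ordinary vertices} $Lh$ and \emph{hubs} $F_iB_ih$, and the hub $F_iB_ih$ is adjacent to the $60$ ordinary vertices $Lb_ih$, $b\in B$. An ordinary vertex has level $k$ if its distance to $L$ is $2k$. A hub has level $k$ if its distance to $L$ is $2k-1$.

Let $\omega=(x,i_0)$. The points in the $a$-orbit of a point $(hx,i)$ correspond bijectively to the hubs adjacent to $Lh$. Consequently, if we write $g\omega=(h_gx,i_g)$, then $g\mapsto Lh_g$ is a bijection from $\Delta_k$ onto the ordinary vertices of level $k$. Let $\mathcal G_k$ be the $\sigma$-algebra generated by $i_0$ and by the values of $x$ on the ordinary vertices of level at most $k$. The elements $h_g$ with $g\in\Delta_k$ are $\mathcal G_k$-measurable.

Take a hub $F_iB_ih$ of level $k\geq1$, with $Lh$ of level $k-1$. Normalize $h$ inside $F_ih$ by requiring $x(h)\in Y_i$; this choice is $\mathcal G_{k-1}$-measurable. For $b\neq e$ write
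\[
x(b_ih)=f_b\,y_b,\qquad f_b\in F_i,\quad y_b\in Y_i .
\]
Conditionally on $\mathcal G_{k-1}$, the values $x(b_ih)$, taken over all hubs of level $k$ and all $b\neq e$, are independent and Haar distributed. So all the $f_b$ and $y_b$ of level $k$ are conditionally independent, with $f_b$ uniform in $F_i$ and $y_b$ distributed by the normalized measure on $Y_i$. The tuple $(f_b)_{b\neq e}$ is equivalent to $\varepsilon_i(hx)$, which is therefore uniform in $E_i$.

Now let $g\in\Delta_k$ correspond to the vertex $Lb_ih$. The $Y$-coordinate of $\pi(g\omega)$ is $y_b$ and its colour is $b\cdot\varepsilon_i(hx)$. Its other coordinates are the $f$-variables of the hubs of level $k+1$ adjacent to $Lb_ih$, listed in a $\mathcal G_k$-measurable order. Likewise, generation $0$ consists of $i_0$, $x(e)$ and the $f$-variables of level $1$, and so $\pi$ has the law of $W$.

By induction, the generations before $k$ generate the same $\sigma$-algebra as $\mathcal G_{k-1}$ together with the $f$-variables of level $k$. Generation $k$ adds the $y$-variables of level $k$ and the $f$-variables of level $k+1$. Conditionally these are independent and have the laws prescribed by $W$. This proves (2). Every value of $x$ is recovered at some stage, which proves (3).
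\end{proof}

\section{Relative amenability}\label{Sect=Amenability}

Let $N,Q\subseteq M$ be unital von Neumann subalgebras. Recall that $N$ is \emph{amenable relative to $Q$} if there is an $N$-central state on $\langle M,e_Q\rangle$ that restricts to $\tau$ on $M$. This is the case if $uNu^\ast\subseteq Q$ for a unitary $u\in M$, as the state $\Tr(u^\ast e_Qu\,\cdot\,)$ shows.

In \cite[Section 3]{BC} relative amenability is shown to pass to finite intersections of special subalgebras. We need the analogue for an infinite family in a free product; compare \cite{Ioana} and \cite{HU}. Let $C=\ast_{i\in I}C_i$ be a free product of groups and let $M=\cL(C)$. For $J\subseteq I$ write $C_J=\ast_{i\in J}C_i$ and $M_J=\cL(C_J)$.

\begin{lemma}\label{Lem=Intersection}
If $N\subseteq M$ is amenable relative to $M_{I\setminus J}$ for every finite $J\subseteq I$, then $N$ is amenable.
\end{lemma}
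\begin{proof}
Fix $J$. Let $Z$ be the set of reduced words in $C_J\ast C_{I\setminus J}$ that do not start with a letter from $C_J$. Then $\ell^2(C)=\ell^2(C_J)\otimes\ell^2(Z)$. As $Z$ is invariant under right multiplication by $C_{I\setminus J}$, the algebra $B(\ell^2(C_J))\otimes1$ lies in $\langle M,e_{M_{I\setminus J}}\rangle$. Define
\[
\Psi_J:B(\ell^2(C))\to\langle M,e_{M_{I\setminus J}}\rangle,\qquad \Psi_J(x)=e_{M_J}xe_{M_J}\otimes1 .
\]
This map is unital, completely positive and $M_J$-bimodular, and it restricts to $\mathbb E_{M_J}$ on $M$.

Let $\Phi_J$ be an $N$-central state extending $\tau$, and put $\varphi_J=\Phi_J\circ\Psi_J$. Then $\varphi_J$ extends $\tau$ as well. Let $u\in N$, $u_J=\mathbb E_{M_J}(u)$ and $\|x\|\leq1$. We have
\[
\varphi_J([u_J,x])=\Phi_J([u_J,\Psi_J(x)])=\Phi_J([u_J-u,\Psi_J(x)]).
\]
The Cauchy--Schwarz inequality now gives $|\varphi_J([u,x])|\leq4\|u-u_J\|_2$, which tends to $0$ as $J$ increases. So any weak$^\ast$ cluster point of $(\varphi_J)_J$ is an $N$-central state on $B(\ell^2(C))$ extending $\tau$.
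\end{proof}

\section{Trace scaling automorphisms and finite generation}\label{Sect=Scaling}

Throughout this section $C$ is a non-trivial perfect icc group that is not inner amenable. We put $Q=\cL(C)$. We embed $C$ into a two-generator group $K$ in such a way that every $t\in\cF(Q)$ is realized by an automorphism of $\wt{\cL(K)}$ that preserves $\wt Q$. We first record a standard consequence of spectral gap.

\begin{lemma}\label{Lem=Gap}
Let $N=Q\otimes N_1$ be a II$_1$ factor and let $\theta\in\cInt(\wt N)$. Then $\theta$ agrees on $\wt Q$ with an inner automorphism of $\wt N$.
\end{lemma}
\begin{proof}
We may assume that $\theta=\id\otimes\theta_0$, where $\theta_0=\lim_n\Ad v_n$ for unitaries $v_n\in N$. Since $C$ is not inner amenable, there are a finite set $C_0\subseteq C$ and $\kappa>0$ such that
\[
\|x-\mathbb E_{N_1}(x)\|_2\leq\kappa\max_{g\in C_0}\|[u_g,x]\|_2,\qquad x\in N .
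\]
After passing to a subsequence we therefore find unitaries $z_n\in N_1$ with $\|v_n^\ast v_{n+1}-z_n\|_2\leq2^{-n}$. The unitaries $v_nz_{n-1}^\ast\cdots z_1^\ast$ form a Cauchy sequence in $\|\cdot\|_2$, and their limit implements $\theta_0$ on $Q$.
\end{proof}

Let $\Alt_\infty$ be the group of finitely supported even permutations of $\NN$, so that $R=\cL(\Alt_\infty)$ is the hyperfinite II$_1$ factor. The group $D=C\times\Alt_\infty$ is perfect and icc. Let $(d_j)_{j\geq1}$ be a sequence in which every element of $D$ occurs infinitely often. Define $f\in D^\ZZ$ by $f(2^j)=d_j$ and $f(n)=e$ for all other $n$. Let $\sigma$ be the shift and set
\[
K=\langle f,\sigma\rangle\subseteq D^\ZZ\rtimes\ZZ .
\]
The supports of two distinct translates of $f$ have at most one point in common. For $j\neq k$, the commutator of the translates by $-2^j$ and $-2^k$ is the element $[d_j,d_k]$ placed at $0$. As $D$ is perfect, $K$ contains $D^{(\ZZ)}=\bigoplus_\ZZ D$ as a normal subgroup. The quotient $\Lambda=K/D^{(\ZZ)}$ is metabelian. We identify $C$ with its copy at the coordinate $0$.

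\begin{proposition}\label{Prop=Scaling}
For every $t\in\cF(Q)$ there is an automorphism $\Theta$ of $B(\ell^2)\otimes\cL(K)$ that scales the trace by $t$ and satisfies $\Theta(\wt Q)=\wt Q$.
\end{proposition}
\begin{proof}
Put $N=\cL(D^{(\ZZ)})=\bigotimes_{n\in\ZZ}(Q\otimes R)$. Then $\wt N$ is a McDuff factor. We also write $\sigma$ for the shift automorphism of $\wt N$, which acts trivially on $B(\ell^2)$.

\vspace{0.3cm}

\noindent{\it A crossed product decomposition.}
Choose a section $s:\Lambda\to K$ and identify $\ell^2$ with $\ell^2(\Lambda)$. The unitaries
\[
w_g=\sum_{h\in\Lambda}e_{gh,h}\otimes u_{s(gh)s(h)^{-1}},\qquad g\in\Lambda,
\]
form a representation of $\Lambda$, and $w_g(1\otimes u_{s(g)})^\ast\in\wt N$. Hence
\[
B(\ell^2)\otimes\cL(K)=\wt N\rtimes_\alpha\Lambda,\qquad\alpha_g=\Ad w_g .
\]
Write $s(g)=h\sigma^{k(g)}$ with $h\in D^\ZZ$. Conjugation by $h$ is the limit of the conjugations by its finite truncations. Therefore
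\begin{equation}\label{Eqn=Shift}
\alpha_g\in\cInt(\wt N)\,\sigma^{k(g)} .
\end{equation}

The action $\alpha$ is centrally free. To see this, let $g\neq e$. If $k(g)\neq0$, place a fixed non-trivial element of $D$ at the coordinate $n$ and let $n\to\infty$. If $k(g)=0$, then $h$ has infinite support; for $n$ in this support, place at the coordinate $n$ an element that does not commute with $h(n)$. In both cases we get a central sequence of group unitaries in $N$, and $\Ad u_{s(g)}$ maps each term to a unitary orthogonal to it.

\vspace{0.3cm}

\noindent{\it Scaling the trace on $\wt N$.}
Choose $\beta\in\Aut(\wt Q)$ scaling the trace by $t$ and $\chi\in\Aut(\wt R)$ scaling the trace by $t^{-1}$. Let both act on $B(\ell^2)\otimes Q\otimes R$, trivially on the remaining tensor factor. Then $\beta\chi$ preserves the trace. So up to an inner automorphism it equals $\id\otimes\gamma$ for some $\gamma\in\Aut(Q\otimes R)$.

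Let $\beta_n,\chi_n,\gamma_n$ be the automorphisms of $\wt N$ obtained by applying $\beta,\chi,\id\otimes\gamma$ to $B(\ell^2)$ and the coordinate $n$. Put
\[
\Theta_0=\beta_0\prod_{n\neq0}\gamma_n,\qquad \gamma^\ZZ=\prod_{n\in\ZZ}\gamma_n .
\]
The automorphism $\Theta_0$ scales the trace by $t$ and preserves $\wt Q$. Modulo inner automorphisms we have $\beta_0=\gamma_0\chi_0^{-1}$, and hence $\Theta_0=\gamma^\ZZ\chi_0^{-1}$. Since $\gamma^\ZZ$ commutes with $\sigma$, we obtain, again modulo inner automorphisms,
\[
\Theta_0\sigma\Theta_0^{-1}\sigma^{-1}=\gamma^\ZZ\,(\chi_0^{-1}\chi_1)\,(\gamma^\ZZ)^{-1}.
\]
Here $\chi_0^{-1}\chi_1$ is a trace preserving automorphism of $B(\ell^2)\otimes R\otimes R$, tensored with the identity. So it is approximately inner, and $\Theta_0$ commutes with $\sigma$ modulo $\cInt(\wt N)$.

\vspace{0.3cm}

\noindent{\it Extension.}
Put $\alpha'_g=\Theta_0\alpha_g\Theta_0^{-1}$. By \eqref{Eqn=Shift} and the previous paragraph, $\alpha'_g\alpha_g^{-1}\in\cInt(\wt N)$ for all $g$. Theorem \ref{Thm=Masuda} gives $\theta\in\cInt(\wt N)$ and an $\alpha$-cocycle $(v_g)_g$ with
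\[
(\theta\Theta_0)\,\alpha_g\,(\theta\Theta_0)^{-1}=\Ad v_g\circ\alpha_g .
\]
Thus $\theta\Theta_0$ extends to an automorphism of $\wt N\rtimes_\alpha\Lambda$ by $w_g\mapsto v_gw_g$. This automorphism scales the trace by $t$ and maps $\wt Q$ onto $\theta(\wt Q)$. By Lemma \ref{Lem=Gap}, an inner perturbation of it preserves $\wt Q$.
\end{proof}

\section{Main theorem: realizing countable fundamental groups}\label{Sect=Main}

We use the following alternatives, in the case of a plain free product.

\begin{theorem}[Theorem A of \cite{Vaes}; see also \cite{Ioana}]\label{Thm=Alternatives}
Let $M=M_1\ast M_2$ be a tracial free product and let $A\subseteq M$ be an amenable von Neumann subalgebra. Then at least one of the following holds:
\begin{enumerate}
\item $A\prec_M\CC$;
\item $\Nor_M(A)''\prec_M M_i$ for some $i\in\{1,2\}$;
\item $\Nor_M(A)''$ is amenable.
\end{enumerate}
\end{theorem}

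The next proposition can also be deduced from the Kurosh type theorem of Houdayer and Ueda \cite{HU}. We give the short proof along the lines of \cite{BC}.

\begin{proposition}\label{Prop=Kurosh}
Let $(r_i)_{i\in I}$ and $(r'_j)_{j\in I'}$ be countably infinite families of positive numbers. If $\cL(\ast_iG_{r_i})\simeq\cL(\ast_jG_{r'_j})$, then $\{r_i\mid i\in I\}=\{r'_j\mid j\in I'\}$.
\end{proposition}
\begin{proof}
Identify the two factors and call them $M$. Put $M_i=\cL(G_{r_i})$ and $N_j=\cL(G_{r'_j})$, and define $M_J$ as in Section \ref{Sect=Amenability}. Fix $j$. By Theorem \ref{Thm=Amplification}, $N_j$ is a non-amenable factor with a Cartan subalgebra $A$. By Theorem \ref{Thm=IPP}(1) we have $N_j'\cap M=\CC$.

\vspace{0.3cm}

\noindent{\it Claim:} $N_j$ is unitarily conjugate to a subalgebra of some $M_i$.

\vspace{0.3cm}

\noindent{\it Proof of the claim.}
We apply Theorem \ref{Thm=Alternatives} to $A$ in each of the decompositions $M=M_J\ast M_{I\setminus J}$, with $J$ finite and non-empty. Alternative (1) is excluded because $A$ is diffuse. Alternative (3) is excluded because $\Nor_M(A)''$ contains $N_j$. So by Lemma \ref{Lem=Conjugate}, $N_j$ can be unitarily conjugated into $M_J$ or into $M_{I\setminus J}$.

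If the second possibility occurred for every $J$, then $N_j$ would be amenable by Lemma \ref{Lem=Intersection}. Hence the first occurs for some $J$, and we take $J$ minimal. If $J$ had more than one element, the same argument applied to $M_J=M_i\ast M_{J\setminus\{i\}}$ would contradict minimality. This proves the claim.

\vspace{0.3cm}

\noindent{\it Remainder of the proof.}
The claim also holds with the two families exchanged. So there are indices $i,k$ and unitaries $u,v$ with $N_j\subseteq uM_iu^\ast\subseteq vN_kv^\ast$. Theorem \ref{Thm=IPP}(1) forces $k=j$ and $v\in N_j$. Hence $N_j=uM_iu^\ast$, and so $P^{1/r'_j}\simeq P^{1/r_i}$. Since $\cF(P)=\{1\}$ we get $r'_j=r_i$. The other inclusion follows by symmetry.
\end{proof}

We first realize $S$ by an infinitely generated group.

\begin{theorem}\label{Thm=Countable}
Let $S\subseteq\Rp$ be a countable subgroup and let $C_S=\ast_{(s,n)\in S\times\NN}G_s$. Then $\cF(\cL(C_S))=S$. The group $C_S$ is perfect and icc, is not inner amenable, and has the Haagerup property.
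\end{theorem}
\begin{proof}
By Theorems \ref{Thm=DR} and \ref{Thm=Amplification},
\[
\cL(C_S)^t\simeq\ast_{(s,n)}P^{t/s}\simeq\cL\big(\ast_{(s,n)}G_{s/t}\big).
\]
For $t\in S$ the group on the right is $C_S$. Conversely, if $\cL(C_S)^t\simeq\cL(C_S)$, then Proposition \ref{Prop=Kurosh} gives $t^{-1}S=S$, so $t\in S$.

A free product of two infinite groups is icc and not inner amenable. Each $G_s$ is perfect, and it has the Haagerup property because $\cL(G_s)$ does, see Section \ref{Sect=P}. Both properties pass to free products \cite{CCJJV}.
\end{proof}

Fix an icc group $\Gamma$ with property (T) and $\cF(\cL(\Gamma))=\{1\}$. Such groups exist by \cite{CDHK}, \cite{CIOS}, and property (T) implies that they are finitely generated.

\begin{theorem}\label{Thm=FinitelyGenerated}
Let $C$ be a non-trivial perfect icc group that has the Haagerup property and is not inner amenable. Let $K\supseteq C$ be the group of Section \ref{Sect=Scaling}. Then
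\[
G=K\ast_C(C\times\Gamma)
\]
is a finitely generated icc group and $\cF(\cL(G))=\cF(\cL(C))$.
\end{theorem}
\begin{proof}
The group $G$ is generated by $f$, $\sigma$ and $\Gamma$. Put $M=\cL(G)$, $Q=\cL(C)$, $V=\cL(\Gamma)$ and $M_1=Q\otimes V$, so that $M=M_1\ast_Q\cL(K)$. By Theorem \ref{Thm=IPP}(1) we have $V'\cap M=Q$. In particular $M$ is a factor.

\vspace{0.3cm}

\noindent{\it The inclusion $\cF(Q)\subseteq\cF(M)$.}
Let $t\in\cF(Q)$ and let $\Theta$ be given by Proposition \ref{Prop=Scaling}. We have
\[
\wt M=(\wt Q\otimes V)\ast_{\wt Q}\big(B(\ell^2)\otimes\cL(K)\big).
\]
The automorphisms $\Theta|_{\wt Q}\otimes\id_V$ and $\Theta$ agree on $\wt Q$. They commute with the trace preserving conditional expectations onto $\wt Q$. So together they define an automorphism of $\wt M$, which scales the trace by $t$.

\vspace{0.3cm}

\noindent{\it Locating $M_1$.}
Conversely, let $t\in\cF(M)$ with $t\leq1$. Choose a projection $p\in Q$ of trace $t$ and an isomorphism $\theta:M\to pMp$.

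The group $K$ is an extension of $D^{(\ZZ)}$ by an amenable group, so it has the Haagerup property \cite{CCJJV}. Hence the property (T) factor $\theta(V)$ intertwines neither into $\cL(K)$ nor into $Q$. By Theorem \ref{Thm=IPP}(2) we get $\theta(V)\prec_M M_1$. Together with its relative commutant, $\theta(V)$ generates the factor $\theta(M_1)$. So by Lemma \ref{Lem=Conjugate} we may assume, after a unitary conjugacy, that $\theta(M_1)\subseteq pM_1p$.

The same argument applied to $\theta^{-1}(Vp)$ gives a unitary $u\in M$ with
\[
uM_1u^\ast\subseteq u\,\theta^{-1}(pM_1p)\,u^\ast\subseteq M_1 .
\]
By Theorem \ref{Thm=IPP}(1) we have $u\in M_1$. Therefore $\theta(M_1)=pM_1p$, that is,
\[
\theta(Q)\otimes\theta(V)=pQp\otimes V .
\]

\vspace{0.3cm}

\noindent{\it Separating the tensor factors.}
Let $(\phi_n)_n$ be compact, unital, trace preserving, completely positive maps on $pQp$ that converge pointwise to the identity. By property (T), $\phi_n\otimes\id$ converges uniformly on the unit ball of $\theta(V)$. Hence $\theta(V)\prec_{pM_1p}1\otimes V$. The relative commutant of $\theta(V)$ is a factor, so \cite[Proposition 12]{OP} applies. It gives $s>0$ such that, after a unitary conjugacy, $pM_1p=Q^{t/s}\otimes V^s$ and $\theta(V)\subseteq V^s$.

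Put $Z=\theta(V)'\cap V^s$. Taking relative commutants we find
\[
\theta(Q)=Q^{t/s}\otimes Z,\qquad V^s=Z\otimes\theta(V).
\]
By the first equality $Z$ is a factor with the Haagerup property. By the second it has property (T). So $Z\simeq M_k(\CC)$ for some $k$. Then $V^s\simeq V^k$, and $s=k$ because $\cF(V)=\{1\}$. We conclude that $Q\simeq Q^{tk/s}=Q^t$.
\end{proof}

Theorem \ref{Thm=B} is Theorem \ref{Thm=Amplification}. Combining Theorems \ref{Thm=Countable} and \ref{Thm=FinitelyGenerated} we obtain Theorem \ref{Thm=A} in the following form.

\begin{theorem}
Let $S\subseteq\Rp$ be a countable subgroup and let $K$ be the two-generator group associated with $C_S$. Then $G=K\ast_{C_S}(C_S\times\Gamma)$ is finitely generated and icc, and $\cF(\cL(G))=S$.
\end{theorem}

\begin{remark}
Torsion is essential to our proof of Theorem \ref{Thm=B}, since $r$ is a sum of reciprocals of orders of finite subgroups. We do not know whether $G$ in Theorem \ref{Thm=A} can be chosen torsion-free or, for instance when $S=2^\ZZ$, finitely presented. Our methods do not decide whether the uncountable proper subgroups of \cite{PVFundamental} occur for group factors.
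\end{remark}

\end{document}
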